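\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Sph}{\mathbb S}
\newcommand{\cI}{\mathcal I}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\DeclareMathOperator{\ax}{ax}
\DeclareMathOperator{\imm}{imm}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\cofib}{cofib}

\begin{document}
\pagestyle{plain}

\title{Axial maps and the Brown-Peterson obstruction}
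\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compare real with complex projective spaces in stable cohomotopy to solve the existence problem for axial maps $P^m\times P^n\to P^d$, for all $m$, $n$ and $d$, up to a universal additive constant in the three dimensions. To this accuracy, the Brown-Peterson obstruction of Astey and Davis is the only one. In particular, every nonimmersion of a real projective space lies within a bounded distance of one implied by Davis's theorem of 1984. The generalized vector field problem is solved to the same accuracy in the metastable range.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

A map $f:S^m\times S^n\to S^d$ is \emph{biskew} if $f(-x,y)=f(x,-y)=-f(x,y)$. The induced map $P^m\times P^n\to P^d$ of real projective spaces is called \emph{axial}. Let $\ax(m,n)$ be the least $d$ for which such a map exists. The problem of finding this number goes back to the work of Hopf \cite{Hopf} and Stiefel \cite{Sti} on nonsingular bilinear maps. It contains the immersion problem for $P^n$ \cite{AGJ}, the computation of the topological complexity of $P^n$ \cite{FTY}, and the metastable part of the generalized vector field problem \cite{HH}.

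\medskip\noindent
The main general lower bounds come from the Brown-Peterson Euler class studied by Astey \cite{Ast} and Davis \cite{Dav84}. They have been improved in many families using $tmf$ and $ER(2)$ \cite{BDM,KW,Dav11}. The general upper bounds come from the bilinear maps of Lam \cite{Lam} and Milgram \cite{Mil}, and the gap between the two is unbounded. For example, let $\alpha(n)$ be the number of ones in the binary expansion of $n$. Milgram immerses $P^n$ about $\alpha(n)$ dimensions below $2n$, whereas Davis's nonimmersions typically lie about $6\alpha(n)$ dimensions below $2n$.

\medskip\noindent
Our aim is to close this gap, up to a constant, for all $m$ and $n$. Our strategy resembles the one behind the real pairs of Kitchloo, Lorman and Wilson \cite{KLW}. They study a space such as $BO$ by mapping it to a torsion-free space such as $BU$, producing classes there, and confining the remaining work to the coefficient ring. We work in twisted stable cohomotopy with the map
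\[ P^{2a+1}\times P^{2b+1}\longrightarrow \C P^a\times\C P^b. \]
On the complex side we divide Euler classes by powers of $2$. A relation in the coefficients, which here are the stable stems of the Klein four group, then kills the Euler class on the real side. As in \cite{KLW}, no differential is computed for the space of interest.

\medskip\noindent
One definition is enough to state the applications. We write $\N=\{0,1,\dots\}$, and $\nu$ for the $2$-adic valuation, with $\nu(0)=\infty$.

\begin{defn}
For $p,q\in\N$ let $c(p,q)=\nu\binom{p+q}{p}$, the number of carries in the binary addition of $p$ and $q$. For $m,n\in\N$ put
\[ K(m,n)=\max\{\,2(p+q-c(p,q)) \;:\; 2(p+c(p,q))\le m,\ \ 2(q+c(p,q))\le n\,\}. \]
\end{defn}

\begin{thm}\label{axial}
There is a constant $C$ such that, for all $m,n\ge1$,
\[ K(m-1,n-1)\ \le\ \ax(m,n)\ \le\ K(m+C,n+C)+C. \]
In particular, the mean of $|\ax(m,n)-K(m,n)|$ over $1\le m,n\le X$ is bounded independently of $X$.
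\end{thm}

Let $\imm(n)$ be the least $d$ such that $P^n$ immerses in $\R^d$. Davis \cite{Dav84} proved that $P^{2(m+\alpha(m)-1)}$ does not immerse in $\R^{4m-2\alpha(m)}$. In other words, $\imm(n)>D(n)$, where
\[ D(n)=\max\{\,4m-2\alpha(m)\;:\;m\in\N,\ 2(m+\alpha(m)-1)\le n\,\}. \]

\begin{thm}\label{immersion}
There is a constant $C$ such that, for every $n\ge1$,
\[ D(n)\ <\ \imm(n)\ \le\ D(n+C)+C. \]
In particular, the mean of $\imm(n)-D(n)$ over $1\le n\le X$ is bounded independently of $X$.
\end{thm}

The generalized vector field problem asks how many independent sections a multiple of the Hopf line bundle $\xi_m$ over $P^m$ has.

\begin{thm}\label{fields}
Let $m\ge1$ and $2\le r<k$, and let $C$ be as in Theorem \ref{axial}. If $k\le K(m-1,r-2)$, then $k\xi_m$ does not have $r$ linearly independent sections. If $k>K(m+C,r+C)+C$ and $m<2(k-r)$, then it does.
\end{thm}

\begin{remark}
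The existence statements are the new part of these theorems. The lower bound in Theorem \ref{axial} is a form of the obstruction of \cite{Ast,Dav84}, and we include a short proof. Stable cohomotopy Euler classes were used to construct equivariant maps by Stolz \cite{Sto}, and Gonz\'alez \cite{Gon} proposed adapting his method to embeddings of projective spaces.
\end{remark}

\begin{remark}
We do not compute $C$, which comes in part from the thick subcategory theorem. Note also that $K$ and $D$ have arbitrarily large jumps. The theorems locate the corresponding jumps of $\ax$ and $\imm$ only to within a bounded distance.
\end{remark}

\section{Preliminaries and the general result}

Let $T=S^1\times S^1$ and $V=\{\pm1\}^2\subset T$. Let $L_1,L_2$ be the coordinate characters of $T$, and put
\[ L_3=L_1\otimes L_2,\qquad \rho=L_1+L_2+L_3. \]
We write $e$ and $w$ for the inclusions $S^0\to S^{L_3}$ and $S^0\to S^\rho$, and for their suspensions by virtual representations.

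\medskip\noindent
Let $\Sph$ be the $2$-complete sphere. Unless we say otherwise, we work in the symmetric monoidal $\infty$-category $\mathcal C$ of $\Sph$-modules with Borel $T$-action. A \emph{class of degree $N$} in an object $Z$ is a homotopy class $S^{-NL_3}\to Z$. For $a,b\ge0$ put
\[ X_{a,b}=\cofib(S^{-(a+1)L_1}\to\Sph)\otimes\cofib(S^{-(b+1)L_2}\to\Sph), \]
and put $X_{a,b}=0$ if $a<0$ or $b<0$. This object is dual to $(S^{2a+1}\times S^{2b+1})_+$. Its classes of degree $N$ form the $2$-completed stable cohomotopy of $\C P^a\times\C P^b$ twisted by $NL_3$, and $e^N$ is the Euler class.

Restricting the action to $V$ pulls classes back to $P^{2a+1}\times P^{2b+1}$. A section of the sphere bundle of $NL_3$ over that space is the same as a biskew map $S^{2a+1}\times S^{2b+1}\to S^{2N-1}$.

\begin{defn}
Given $a,b,N\in\N$, put, for $k\in\N$,
\[ \Delta_k=\{(p,q)\in\N^2: p\le a-k,\ q\le b-k,\ p+q\ge N+k\},\qquad \delta_k=a+b-N-3k. \]
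The triple $(a,b,N)$ is \emph{unobstructed} if $c(p,q)>k$ for all $k$ and all $(p,q)\in\Delta_k$. Equivalently, $2N>K(2a,2b)$.
\end{defn}

The points $(a,0)$ and $(0,b)$ show that an unobstructed triple has $N>\max(a,b)$. The conditions $p,q\ge0$ in $\Delta_k$ are then redundant, and $\Delta_k$ is nonempty exactly when $\delta_k\ge0$.

Our first ingredient concerns only the complex projective spaces.

\begin{thm}\label{divide}
There is a constant $C_0$ with the following property. For every unobstructed $(a,b,N)$ there are classes $z_k$ of degree $N+k$ in $X_{a-k,b-k}$, for $k\ge C_0$, such that
\begin{enumerate}[(i)]
\item $z_{C_0}=e^{N+C_0}$;
\item $ez_k$ restricts to $2z_{k+1}$;
\item $z_k=0$ if $\delta_k<0$.
\end{enumerate}
\end{thm}

The second concerns only the coefficients. It is an analogue for $V$ of the existence half of the Bredon-Landweber theorem for the group of order two \cite{Lan}.

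\begin{thm}\label{coefficients}
There are a constant $C_1$ and $2$-local stable $V$-maps $v_k:S^{k\rho}\to S^0$, for $k\in\N$, such that
\[ v_{k+1}\circ w=2v_k\qquad\text{and}\qquad w\circ v_0=2^{C_1}w. \]
\end{thm}

Together they give the general result. Put $C_2=C_0+C_1+2$.

\begin{thm}\label{general}
Let $a,b,N\in\N$.
\begin{enumerate}[(i)]
\item If there is a biskew map $S^{2a+1}\times S^{2b+1}\to S^{2N-1}$, then $(a,b,N)$ is unobstructed.
\item If $(a,b,N)$ is unobstructed and $a,b\ge C_2$, then there is a biskew map
\[ S^{2(a-C_2)+1}\times S^{2(b-C_2)+1}\longrightarrow S^{2(N+C_2)-1}. \]
\end{enumerate}
\end{thm}

\section{Background: Vanishing lines and filtered products}

Let $\mathcal A$ be the mod $2$ Steenrod algebra. The Milnor elements $P^s_t$ with $s<t$ and degree less than $7$ are $Q_0$, $Q_1$ and $P^1_2$, of degrees $1$, $3$ and $6$.

\begin{thm}\label{vanishing}
\leavevmode
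\begin{enumerate}[(i)]
\item \cite{Ada} $\Ext_{\mathcal A}^{s,s+n}(\F_2,\F_2)=0$ for $0<n<2s-3$.
\item \cite{AD,MW} Let $d=3$ or $7$. Let $M$ be an $\mathcal A$-module, zero in negative degrees, which is acyclic for every $P^s_t$ with $s<t$ of degree less than $d$. Then $\Ext_{\mathcal A}^{s,s+n}(M,\F_2)=0$ for $n<(d-1)s-\kappa$, where $\kappa$ does not depend on $M$.
\end{enumerate}
\end{thm}

\subsection{Subquotients}
Call a subset of a poset \emph{closed} if it is upward closed, and \emph{open} if its complement is closed. Let $A:\cP^{op}\to\mathcal C$ be a functor on a poset. For closed $J$, let $A(J)$ be the colimit of $A$ over $J$. For closed $J_0\subset J$ put
\[ A(J\setminus J_0)=\cofib(A(J_0)\to A(J)). \]
This depends only on $W=J\setminus J_0$, since the nerve of a union of closed sets is the union of their nerves. If $W'$ is open in $W$, there is a cofiber sequence
\[ A(W\setminus W')\to A(W)\to A(W'). \]
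Thus a class in $A(W)$ has a \emph{component} on $W'$, and it lifts to $A(W\setminus W')$ if this component vanishes. A partition of $W$ into open sets splits $A(W)$ as a direct sum. External tensor products of functors correspond to products of sets.

A monotone map $f:\cP\to\cP'$ and a natural transformation $A\to A'f$ induce a map $A(J\setminus J_0)\to A'(J'\setminus J_0')$ whenever $f(J)\subset J'$ and $f(J_0)\subset J'_0$. Up to homotopy, this map depends only on the homotopy class of the transformation. It is also unchanged if we replace $f$ by some $f'\le f$ with the same properties and compose the transformation with $A'f\to A'f'$.

\subsection{Products}
We use two diagrams. The first is
\[ B(i,j)=S^{-iL_1-jL_2},\qquad (i,j)\in\N^2, \]
with maps dual to the inclusions. Thus $B([0,a]\times[0,b])=X_{a,b}$. The second is the tower $F$ with $F^s=\Sph$ for $s\in\N$, in which each map $F^{s+1}\to F^s$ is $2$.

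Since $\Sph/2$ has no unital multiplication, we cannot multiply in $F$ itself. We therefore weaken the order. Let $\cM$ be the set $\N$ ordered by
\[ s\preceq s'\iff s'=s\ \text{ or }\ s'\ge s+4. \]
The use of a vanishing line in a deformation of spectra to construct products, as in the next lemma, is an idea of Burklund \cite{Bur}.

\begin{lemma}\label{products}
There are natural transformations
\[ B(m)\otimes B(m')\to B(m+m')\ \text{ on }\N^2\times\N^2,\qquad F^s\otimes F^{s'}\to F^{s+s'}\ \text{ on }\cM\times\cM, \]
which are unital, associative and commutative up to homotopy. Moreover, for $n'\le n$, the following transformations on $\cM^n$ are homotopic:
\begin{gather*}
F^{s_1}\otimes\dots\otimes F^{s_n}\to F^{s_1+\dots+s_n}\to F^{s_1+\dots+s_{n'}},\\
F^{s_1}\otimes\dots\otimes F^{s_n}\to F^{s_1}\otimes\dots\otimes F^{s_{n'}}\otimes(F^0)^{\otimes(n-n')}\to F^{s_1+\dots+s_{n'}}.
\end{gather*}
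\end{lemma}

\begin{proof}
Let $f,g$ be functors from a poset to an $\infty$-category. Suppose that $\Map(f(p_0),g(p_d))$ is $d$-connected for every chain $p_0<\dots<p_d$ with $d\ge0$. Then there is a unique homotopy class of transformations $f\to g$. Indeed, the skeleta of the nerve present the space of transformations as the limit of a tower. The fibers of this tower are products of spaces of extensions over $\Delta^d$ of maps $\partial\Delta^d\to\Map(f(p_0),g(p_d))$, so they are nonempty and connected.

Apply this to the functors $\C^{i_1}\oplus\dots\oplus\C^{i_n}$ and $\C^{i_1+\dots+i_n}$ from $\N^n$ to Hermitian spaces and isometric embeddings. The relevant Stiefel manifolds are $2d$-connected. So $i\mapsto\C^i$ has a product, which is unital, associative and commutative by uniqueness. The symmetric monoidal functors $W\mapsto S^{-W\otimes L_1}$ and $W\mapsto S^{-W\otimes L_2}$ now give the product on $B$.

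For $F$, consider the filtered $E_\infty$-ring
\[ \Gamma^t=\Tot\,\tau_{\ge t}\bigl(H\F_2^{\wedge\bullet+1}\bigr), \]
the mod $2$ version of a construction of \cite{GIKR}. It is complete, $\Gamma^t=\Sph$ for $t\le0$, and $\pi_n(\Gamma^t/\Gamma^{t+1})=\Ext_{\mathcal A}^{t-n,t}(\F_2,\F_2)$. Hence $2$ lifts to some $h_0\in\pi_0\Gamma^1$. By Theorem \ref{vanishing}(i), $\pi_n\Gamma^t=0$ when $n>0$ and $3n+3<2t$. The components of $\Omega^\infty\Gamma^t$ are therefore $d$-connected when $t\ge4d$.

Take the symmetric monoidal subcategory of filtered $\Gamma$-modules whose objects are the shifts $\Gamma(s)$, and whose maps $\Gamma(s+t)\to\Gamma(s)$, for $t\ge0$, form the component of $h_0^t$ in $\Omega^\infty\Gamma^t$. Forgetting the filtration is symmetric monoidal and sends the tower of maps $h_0$ to $F$. Along a chain of length $d$ in $\cM^n$, the sum of the coordinates changes by at least $4d$. By the first paragraph, all the required transformations exist and are unique in this subcategory.
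\end{proof}

We put $A(i,j,s)=B(i,j)\otimes F^s$. It has a product when restricted to $\N^2\times\cM$, and in particular when restricted to $\N^2\times4\N$.

\section{Proof of the main theorems}

\subsection{Intervals}
Let $\cI_N=\{(i,j)\in\N^2:i+j\ge N\}$. We identify $(i,j)\in\cI_N$ with the interval of integers $[N-j,i]$. Then $\cI_N$ is the set of intervals which meet $[0,N]$, ordered by inclusion, and addition $\cI_N\times\cI_{N'}\to\cI_{N+N'}$ is addition of intervals.

The object $B(\{(0,0)\})$ is dual to $T_+$, and $e$ is nonequivariantly null. So $e$ lifts to a class in $B(\cI_1)$. We fix a lift and regard $e^N$ as a class in $B(\cI_N)$.

For an interval $I$, let $\nu(I)=\max_{t\in I}\nu(t)$. The \emph{scale} of $I$ is the least $r\ge0$ such that the length $\max I-\min I$ is less than $2^r$. For $I$ of scale $r$ put
\[ \lambda(I)=\begin{cases}\nu(I)&\text{if }\nu(I)\ge20r,\\ 20r+4&\text{if }20r-16<\nu(I)<20r,\\ 20r-12&\text{if }\nu(I)\le20r-16.\end{cases} \]
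Call $I$ \emph{sharp} in the first case and \emph{blunt} otherwise. Points are sharp, and blunt intervals have $\lambda(I)\ge\nu(I)+4$. We will often use that
\begin{equation}\label{short}
\text{an interval of scale less than $r$ with $\lambda>20r-16$ is sharp.}
\end{equation}

\begin{lemma}\label{lambda}
\leavevmode
\begin{enumerate}[(i)]
\item Let $I\subset I'$, with $I'$ of scale $r$. Either $\lambda(I)=\lambda(I')$ and the two intervals are both sharp or both blunt, or $\lambda(I)\le\lambda(I')-4$ and $\lambda(I)<20r$.
\item $\lambda(I_1+I_2)\ge\min(\lambda(I_1),\lambda(I_2))$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We may assume $r\ge1$. If $\nu(I)\le20r-16$, then $\lambda(I)$ is $20r-12$ or at most $20r-16$, while $\lambda(I')$ is $20r-12$ or at least $20r$. The claim follows in this case.

Otherwise $\nu(I)=\nu(I')$, because $I'$ contains at most one multiple of $2^r$. If $I'$ is sharp or $I$ has scale $r$, the first alternative holds. In the remaining case $I$ is sharp by \eqref{short} and $I'$ is blunt, so the second holds.

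(ii) Let $I=I_1+I_2$ have scale $r$. We may again assume $r\ge1$. The shorter summand, say $I_1$, has scale less than $r$. If $\lambda(I_1)\le20r-16$ we are done. Otherwise $\lambda(I_1)=\nu(t)$ for some $t\in I_1$. If $\nu(I_2)\ge\nu(t)$, then $\lambda(I)\ge\nu(I)\ge\nu(t)$. If not, then $\lambda(I_2)=\lambda(t+I_2)\le\lambda(I)$ by (i).
\end{proof}

\subsection{The classes $e^{2^k}$}
For $0<t<2^k$ we have $\nu\binom{2^k}{t}=k-\nu(t)$. The next lemma lifts this divisibility to stable cohomotopy. Put $\phi_k(I)=\max(0,k-\lambda(I))$.

\begin{lemma}\label{power}
The class $e^{2^k}$ in $B(\cI_{2^k})=A(\cI_{2^k}\times\N)$ lifts to a class $\tilde u_k$ in
\[ A\bigl(\{(I,s)\in\cI_{2^k}\times\N: s\ge\phi_k(I)\}\bigr). \]
\end{lemma}

\begin{proof}
We first work on $\N^2\times4\N$. Put $\psi_k=4\fl{\phi_k/4}$ and
\[ J_k=\{(I,s)\in\cI_{2^k}\times4\N:s\ge\psi_k(I)\},\quad J_k'=\{(I,s)\in\cI_{2^{k+1}}\times4\N:s\ge\psi_k(I)\}. \]
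By Lemma \ref{lambda} these sets are closed and $J_k+J_k\subset J'_k$. Also $J_{k+1}\subset J_k'$.

For $0\le l\le k$ write $k-l=s+\epsilon$, with $s\in4\N$ and $0\le\epsilon\le3$. Let $\Lambda_l\subset J_k$ and $\Lambda'_l\subset J'_k$ consist of the pairs $(I,s)$ with $\lambda(I)=l$ and this value of $s$. They are open by Lemma \ref{lambda}(i).

We construct classes $u_k$ of degree $2^k$ in $A(J_k)$, starting from $u_0=e$, such that $u_{k+1}$ maps to $u_k^2$ in $A(J'_k)$ and
\begin{equation}\label{hyp}
\text{the component of $u_k$ on each $\Lambda_l$ is divisible by $2^\epsilon$.}
\end{equation}
Suppose $u_0,\dots,u_k$ are given. It suffices to prove that
\begin{equation}\label{step}
\text{the component of $u_k^2$ on each $\Lambda'_l$ is divisible by $2^{\epsilon+1}$.}
\end{equation}
Indeed, $J'_k\setminus J_{k+1}$ is the union of the $\Lambda'_l$ with $\epsilon=3$. Each $A(\Lambda'_l)$ has a tensor factor $\Sph/16$ and is killed by $16$. So $u_k^2$ lifts to a class $u_{k+1}$, and \eqref{hyp} for $u_{k+1}$ is either vacuous or given by \eqref{step}.

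Fix $l$. Let $\Lambda$ be the union of those $\Lambda_{l'}$ with $l'\le l$ which have the same value of $s$. The component of $u_k$ on $\Lambda$ is divisible by $2^\epsilon$. Let $O$ be open in $\Lambda'_l$, let $W\subset J_k\times J_k$ be its preimage, and let $\sigma$ be the flip. Suppose that
\begin{equation}\label{halves}
W=W'\sqcup\sigma W',\quad\text{with $W'$ open and contained in $J_k\times\Lambda$.}
\end{equation}
The component of $u_k^2$ on $O$ is then the sum of the contributions of $W'$ and $\sigma W'$. These are equal, because the product is commutative and the flip of $S^{-2^kL_3}\otimes S^{-2^kL_3}$ is homotopic to the identity. Each is divisible by $2^\epsilon$. So \eqref{halves} implies \eqref{step} on $O$.

There are three cases. When $s=0$ we treat the blunt and sharp parts of $\Lambda'_l$ separately; both are open by Lemma \ref{lambda}(i).

\medskip\noindent
\emph{Case 1: $s>0$.} Take $O=\Lambda'_l$. In a pair $((I_1,s_1),(I_2,s_2))$ of $W$, one member has $\lambda(I_i)\le l$, by Lemma \ref{lambda}(ii). That member has $s_i\ge s$. Hence it lies in $\Lambda$, and the other has second coordinate $0$. So \eqref{halves} holds with $W'=\{s_1=0\}$.

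\medskip\noindent
\emph{Case 2: $s=0$, and $O$ is the blunt part.} The intervals of $O$ have a common scale $r\ge1$, determined by $l$. Let $(I_1,I_2)$ belong to $W$ and have sum $I$. Both members have $\lambda>k-4\ge l-4\ge20r-16$. The shorter one, say $I_1$, has scale less than $r$ and is sharp by \eqref{short}. So it contains some $t$ with $\nu(t)>l-4\ge\nu(I)$. Since $t+I_2\subset I$, we get
\[ \nu(I_2)=\nu(t+I_2)\le l-4<\lambda(I_2),\qquad\lambda(I_2)=\lambda(t+I_2)\le l. \]
Thus $I_2$ is blunt, has scale $r$ by \eqref{short}, and lies in $\Lambda$. So \eqref{halves} holds, with $W'$ the set of pairs whose first member has scale less than $r$.

\medskip\noindent
\emph{Case 3: $s=0$, and $O$ is the sharp part.} Here we use the binomial theorem. For $r\ge0$ put
\begin{gather*}
\Xi_r(p,q)=\{(i,j)\ge(p,q): i+j<p+q+2^r\},\\
R_r=\bigoplus_{p,q\in\N}\bigl[S^{-(p+q)L_3},\,B(\Xi_r(p,q))\otimes F^0/F^4\bigr].
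\end{gather*}
Thus $\Xi_r(p,q)\subset\cI_{p+q}$ consists of the intervals of scale at most $r$ containing $p$. By Lemma \ref{products}, $R_r$ is a bigraded commutative ring, and $16R_r=0$. For $r\ge1$ the kernel of the restriction $R_r\to R_{r-1}$ has square zero, since a sum of two intervals of scale $r$ has scale $r+1$.

Let $j_r=\max(0,20r-8)$ and $j_r\le j\le k$. An interval of scale at most $r$ with $\psi_j=0$ has $\lambda>20r-12$, and therefore contains a multiple of $2^r$. If $2^r$ divides $N$, the intervals in $\cI_N$ of scale at most $r$ which contain a multiple of $2^r$ are partitioned into the relatively open sets $\Xi_r(t,N-t)$, with $2^r\mid t$ and $0\le t\le N$. So the component of $u_j$ on the pairs $(I,0)$ with $I$ of scale at most $r$ has an image $\bar u_j\in R_r$. In the same way $u_j^2$ has image $\bar u_j^2$, and $\bar u_{j+1}=\bar u_j^2$ for $j<k$. These images are compatible with restriction in $r$.

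Write $\bar u_{j_r}=y+y'+n$, where $y$ and $y'$ are the terms of bidegrees $(2^{j_r},0)$ and $(0,2^{j_r})$. We claim that
\begin{equation}\label{binomial}
\bar u_j=(y+y')^{2^{j-j_r}}\qquad\text{for }20r\le j\le k.
\end{equation}
For $r=0$ we have $n=0$. For $r\ge1$ we have $j_r\ge20(r-1)$, so by induction on $r$ the image of $n$ in $R_{r-1}$ is divisible by $2$. Hence $n^8=0$. Since $j-j_r\ge8$, the numbers $\binom{2^{j-j_r}}{i}$ with $0<i<8$ are divisible by $16$. This proves \eqref{binomial}.

Now take $r=\fl{l/20}$. The intervals of $O$ form the disjoint union of the $\Xi_r(t,2^{k+1}-t)$ with $0<t<2^{k+1}$ and $\nu(t)=l$. The component of $u_k^2$ on such a set is the term of $\bar u_k^2$ of bidegree $(t,2^{k+1}-t)$. By \eqref{binomial} it is a multiple of $\binom{2^{k+1-j_r}}{t/2^{j_r}}$, which has valuation $k+1-l=\epsilon+1$.

\medskip
This proves \eqref{step} and constructs the $u_k$. Finally, let $\tilde J$ be defined like $J_k$, but with $s\in\N$. Rounding $s$ down to a multiple of $4$ shows by cofinality that $A(J_k)\simeq A(\tilde J)$. The part of $\tilde J$ lying below $\phi_k$ is the disjoint union of the open sets $\{\lambda=l\}\times[s,s+\epsilon)$. The component of $u_k$ on such a set is the image of its component on $\Lambda_l$ under the reduction $\Sph/16\to\Sph/2^\epsilon$.

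This reduction is killed by $2^\epsilon$. For $\epsilon\ne1$ that is true of the identity of $\Sph/2^\epsilon$. For $\epsilon=1$, twice the identity of $\Sph/2$ factors through $\eta$ on the top cell, and the reduction has even degree on that cell. By \eqref{hyp} all these components vanish, and $u_k$ lifts to the required class.
\end{proof}

\subsection{Dividing the Euler class}
Put
\[ c_\ell(p,q)=\sum_{i>\ell}\bigl(\fl{(p+q)/2^i}-\fl{p/2^i}-\fl{q/2^i}\bigr). \]
Each term is $0$ or $1$, and $c_0=c$. For $\delta\ge0$ let $\ell(\delta)=20r+4$, where $r$ is the scale of an interval of length $\delta$. Since $\ell$ grows logarithmically, we may define
\[ C_0=\max_{\delta\ge0}\bigl(\ell(\delta)-\fl{\delta/3}\bigr). \]

\begin{lemma}\label{carries}
Let $(a,b,N)$ be unobstructed, $\delta_k\ge0$ and $\ell=\ell(\delta_k)$. Then $c_\ell\ge k-C_0$ on $\Delta_k$.
\end{lemma}

\begin{proof}
If $c_\ell$ is constant on $\Delta_k$, evaluate it at a point of the nonempty set $\Delta_{k+\fl{\delta_k/3}}$. There $c_\ell\ge c-\ell>k+\fl{\delta_k/3}-\ell\ge k-C_0$.

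Otherwise the minimum is attained at a point $z$ having a neighbor in $\Delta_k$ with a larger value. By symmetry we may suppose that the two points are $(p-1,q)$ and $(p,q)$, in some order. We have
\[ c_\ell(p,q)-c_\ell(p-1,q)=\max(0,\nu(p+q)-\ell)-\max(0,\nu(p)-\ell). \]
If $z=(p,q)$, then $2^\ell\mid p$. If $z=(p-1,q)$, then the coordinates of $z$ have sum $-1$ modulo $2^\ell$. In both cases the terms of $c(z)$ with $i\le\ell$ vanish, so $c_\ell(z)=c(z)>k$.
\end{proof}

\begin{proof} (of Theorem \ref{divide}).
We start with a construction for any $a',b',N'\in\N$ with $\delta=a'+b'-N'\ge0$. Let $\cH$ be a set of integers $h>\ell(\delta)$ such that $N_0=N'-\sum_{\cH}2^h\ge0$. Let $\cP$ be the set of tuples
\[ (I_0,(I_h))\in\cI_{N_0}\times\prod_{h\in\cH}\cI_{2^h} \]
whose sum, as a point of $\N^2$, lies in $[0,a']\times[0,b']$. It is open, and all its intervals have length at most $\delta$. Say that $\cH$ \emph{supports} $s\in\N$ if $\sum_{\cH}\phi_h(I_h)\ge s$ on $\cP$.

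For $h\in\cH$ and intervals $I\subset I'$ of length at most $\delta$, Lemma \ref{lambda}(i) gives $\phi_h(I')\preceq\phi_h(I)$. So, over the intervals of length at most $\delta$ in $\cI_{2^h}$, we may form the subquotient $A(\{s\succeq\phi_h(I)\})$ using $\cM$. It maps to the subquotient $A(\{s\ge\phi_h(I)\})$ formed using $\N$. This map is an equivalence, since both sides have finite filtrations with quotients $B(\{I\})\otimes F^{\phi_h(I)}$.

We may therefore multiply $e^{N_0}$ and the classes $\tilde u_h$ by Lemma \ref{products}. If $\cH$ supports $s$, the component over $\cP$ gives a class $z(\cH,s)$ of degree $N'$ in
\[ A\bigl([0,a']\times[0,b']\times[s,\infty)\bigr)=X_{a',b'}\otimes F^s=X_{a',b'}. \]
These classes have the following properties.
\begin{enumerate}[(a)]
\item $z(\emptyset,0)=e^{N'}$, and $z(\cH,s)=2z(\cH,s+1)$ if $\cH$ supports $s+1$.
\item For fixed $\cH$ and $s$, the class is compatible with restriction to smaller $a'$ and $b'$, and increasing $N'$ by one multiplies it by $e$. If these operations make $\delta$ negative, then $\cP$ becomes empty and the class becomes zero.
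\item If $\cH'\subset\cH$ and $\cH'$ supports $s$, then $\cH$ supports $s$ and $z(\cH,s)=z(\cH',s)$.
\end{enumerate}
The first two follow from naturality. For (c), the last assertion of Lemma \ref{products} lets us map the factors $F^{s_h}$ with $h\notin\cH'$ to $F^0$ before multiplying. This replaces $\tilde u_h$ by $e^{2^h}$, which is then absorbed into $e^{N_0}$.

Now let $(a',b',N')=(a-k,b-k,N+k)$, with $k\ge C_0$ and $\delta_k\ge0$, and let $\ell=\ell(\delta_k)$. Let $\cH_k$ be the set of $h>\ell$ such that $2^h$ occurs in the binary expansion of $N'$. Let $\cH_k'$ be the subset for which $2^h$ also occurs in that of $N'+1$.

We claim that $\cH'_k$ supports $k-C_0$. For this set, either $N_0<2^{\ell+1}$ or $N_0+1$ is a power of $2$. Hence $c_\ell(t_0,N_0-t_0)=0$ for $0\le t_0\le N_0$. Given a tuple in $\cP$, choose $t_0\in I_0\cap[0,N_0]$, and choose $t_h\in I_h\cap[0,2^h]$ of maximal valuation. Either $\nu(t_h)=\nu(I_h)$ or $t_h\in\{0,2^h\}$. As $\lambda(I_h)\le\max(\nu(I_h),\ell)$, we get
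\[ \phi_h(I_h)\ge\max\bigl(0,h-\max(\nu(t_h),\ell)\bigr)=c_\ell(t_h,2^h-t_h). \]
Put $t=t_0+\sum t_h$, so that $(t,N'-t)\in\Delta_k$. The sum $N_0+\sum2^h$ involves no carries, and the floor function is superadditive. Therefore
\[ \sum\phi_h(I_h)\ge c_\ell(t_0,N_0-t_0)+\sum c_\ell(t_h,2^h-t_h)\ge c_\ell(t,N'-t)\ge k-C_0, \]
by Lemma \ref{carries}. This proves the claim.

Define $z_k=z(\cH'_k,k-C_0)=z(\cH_k,k-C_0)$ if $\delta_k\ge0$, and $z_k=0$ otherwise. Assertion (iii) holds by definition. Assertion (i) follows from (a) and (c); when $\delta_{C_0}<0$ both sides are zero, since $e^{N'}$ comes from $B(\cI_{N'})$.

For (ii), use (b). The restriction of $ez_k$ is zero if $\delta_{k+1}<0$. Otherwise it is the class $z(\cH'_k,k-C_0)$ for the next triple. Since $\cH'_k\subset\cH_{k+1}$, this equals $z(\cH_{k+1},k-C_0)=2z_{k+1}$.
\end{proof}

\subsection{The coefficients}
In this subsection spectra are $2$-local and $V$-spectra are genuine. Let $\bar\rho$ be the reduced real regular representation of $V$, so that $\rho=2\bar\rho$ over $V$. We write $BV^\theta$ for the Thom spectrum $(S^\theta)_{hV}$.

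\begin{lemma}\label{free}
The map $w^2:BV^{-(k+2)\rho}\to BV^{-k\rho}$ factors through a spectrum $Y_k$ of finite type, with cells in dimensions at least $-6k-9$, whose mod $2$ cohomology is acyclic for $Q_0$ and $Q_1$.
\end{lemma}

\begin{proof}
The map factors through $BV^{m\bar\rho}$ with $m=-2k-3$. The cohomology of this spectrum is $\F_2[x,y]U$, where $U$ is the Thom class. Put $d_2=x^2+xy+y^2$ and $d_3=x^2y+xy^2$. As $m$ is odd,
\[ Q_0U=0,\qquad Q_1U=(x^3+y^3+(x+y)^3)U=d_3U. \]
So the $Q_0$-homology is spanned by $U$. Over $\F_2[x^2,y^2]$ the cohomology is free on $U,xU,yU,d_2U$. The operation $Q_1$ is linear over this ring, and
\[ Q_1U=y^2\cdot xU+x^2\cdot yU,\quad Q_1(xU)=x^2d_2U,\quad Q_1(yU)=y^2d_2U,\quad Q_1(d_2U)=0. \]
This is the Koszul complex on $x^2,y^2$, so the $Q_1$-homology is spanned by $d_2U$.

The representation $\bar\rho$ extends to the alternating group $A_4$, and the cohomology of $BA_4^{m\bar\rho}$ is $\F_2[x,y]^{\Z/3}U$. In a minimal cell structure, the only cells below dimension $3m+3$ correspond to $U$ and $d_2U$. Let $M$ consist of these two cells and one $(3m+3)$-cell on which $d_3U$ is nonzero. Then $H^*M$ has basis $U$, $d_2U$ and $d_3U=Q_1U=Q_0(d_2U)$.

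The transfer of the threefold cover gives a map $M\to BV^{m\bar\rho}$, which in cohomology sends these three classes to the classes of the same names. It is therefore surjective in cohomology and an isomorphism on $Q_0$- and $Q_1$-homology. Let $Y_k$ be its cofiber. The composite $M\to BV^{-k\rho}$ is null, because $M$ has dimension $-6k-6$ and the target has its bottom cell in dimension $-6k$.
\end{proof}

The thick subcategory argument below follows Hopkins, Palmieri and Smith \cite{HPS}.

\begin{proof} (of Theorem \ref{coefficients}).
Call a tower of spectra $(Z_k)_{k\ge0}$ \emph{negligible} if for each $i$ there is an $n$ such that $\pi_iZ_{k+n}\to\pi_iZ_k$ is zero for all $k$. Negligible towers are closed under suspension, desuspension, retracts and extensions. Let $(G^k)$ be the canonical mod $2$ Adams tower of the sphere.

Let $Y$ be bounded below and of finite type, and suppose that its Adams $E_2$-term vanishes in stem $i$ and filtrations greater than $s$. Then $\pi_i(Y\wedge G^{s+1})\to\pi_i(Y\wedge G^s)$ is zero. Indeed, correcting successive lifts by $d_1$-boundaries shows that the image has infinite Adams filtration in $Y\wedge G^s$.

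Theorem \ref{vanishing}(ii) now gives a criterion. Suppose each $Z_{k+2}\to Z_k$ factors through a spectrum of finite type, with cells in dimensions at least $-(d-1)k-9$, whose cohomology has the acyclicity required there. Then $(Z_k\wedge G^k)$ is negligible.

With $d=3$, the criterion applies to the stunted projective spectra $Z_k=P^\infty_{-2k}$, since $H^*P^\infty_{-2k-1}$ is $Q_0$-acyclic.

For $d=7$, let $DA(1)$ be the finite even spectrum of \cite{Mat}, whose cohomology is the double of $\mathcal A(1)$ and so is $P^1_2$-acyclic. The coproduct of $P^1_2$ is $P^1_2\otimes1+Q_1\otimes Q_1+1\otimes P^1_2$, and $Q_1$ acts trivially on $H^*DA(1)$. By the K\"unneth formula and Lemma \ref{free}, $H^*(Y_k\wedge DA(1))$ is acyclic for $Q_0$, $Q_1$ and $P^1_2$. Thus $(BV^{-k\rho}\wedge Z\wedge G^k)$ is negligible for $Z=DA(1)$. The finite spectra $Z$ with this property form a thick subcategory. A finite spectrum with nonzero rational homology generates all finite $2$-local spectra as a thick subcategory \cite{HS}. Hence $(BV^{-k\rho}\wedge G^k)$ is negligible.

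Consider the map to geometric fixed points $(S^{-k\rho})^V\to S^0$. By isotropy separation its fiber is built, naturally in $k$, from $BV^{-k\rho}$ and three copies of $P^\infty_{-2k}$, one for each subgroup of order two. So there is an $n$ such that the $n$-fold structure maps vanish on the kernel and the cokernel of the map of towers
\[ \pi_0\bigl((S^{-k\rho})^V\wedge G^k\bigr)\longrightarrow\pi_0G^k. \]
Choose $g_k\in\pi_0G^k$ with $g_0=1$ and $g_{k+1}\mapsto2g_k$. Since $2^ng_k$ is the image of $g_{k+n}$, it has a preimage $\tilde v_k$. The difference between $2\tilde v_k$ and the image of $\tilde v_{k+1}$ lies in the kernel, so it dies after $n$ more steps. Let $v_k$ be the image of $\tilde v_{k+n}$ in $\pi_0(S^{-k\rho})^V=[S^{k\rho},S^0]^V$. Then $v_{k+1}\circ w=2v_k$.

The element $v_0-2^{2n}$ of the Burnside ring has degree zero on $V$-fixed points, so it is a sum of transfers from proper subgroups. The map $w$ is null on every proper subgroup, and so kills these transfers. We take $C_1=2n$.
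\end{proof}

\subsection{The general result}

\begin{proof} (of Theorem \ref{general}(ii)).
Put
\[ \theta_k=(N+k)L_3-(a-k+1)L_1-(b-k+1)L_2,\qquad\Theta_k=\Sigma^2(S^{\theta_k})_{hV}, \]
so that $\theta_{k+1}=\theta_k+\rho$. Let $k\le\min(a,b)$, and write $Z=S^{(N+k)L_3}\otimes X_{a-k,b-k}$. As $V$ acts freely on the product of spheres, the norm $Z_{hV}\to Z^{hV}$ is an equivalence. The connecting maps of the two cofibers defining $X_{a-k,b-k}$ give a map $Z\to\Sigma^2S^{\theta_k}$, and hence
\[ \partial_k:\pi_0Z^{hV}\cong\pi_0Z_{hV}\longrightarrow\pi_0\Theta_k. \]
The fiber of $Z\to\Sigma^2S^{\theta_k}$ has cells in dimensions at least $2(N-\max(a,b))-1\ge1$. So $\partial_k$ is injective. By naturality of the connecting maps, $\partial_{k+1}$ sends the restriction of $ez$ to $w\,\partial_kz$.

Restrict the classes of Theorem \ref{divide} to $V$. For $k\ge C_0$ put $y_k=\partial_kz_k$ if $k\le\min(a,b)$, and $y_k=0$ otherwise. Since $\delta_k\ge0$ implies $3k<\min(a,b)$, we have $wy_k=2y_{k+1}$ for all $k\ge C_0$.

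The maps of Theorem \ref{coefficients} induce $v_j:\Theta_{k+j}\to\Theta_k$, and
\[ 2v_jy_{k+j}=v_{j+1}wy_{k+j}=2v_{j+1}y_{k+j+1}. \]
This element is independent of $j$ and vanishes for large $j$. Hence $2v_0y_k=0$, and so $2^{C_1+1}wy_k=0$. Taking $k=C_0+C_1+1$ gives $w^{C_1+2}y_{C_0}=0$.

Write $(a',b',N')=(a-C_2,b-C_2,N+C_2)$. Since $\partial_{C_2}$ is injective, the stable cohomotopy Euler class of $N'L_3$ over $P^{2a'+1}\times P^{2b'+1}$ vanishes after $2$-completion. It also vanishes after inverting $2$, by the transfer, since the bundle is trivial on the fourfold cover. It lies in a finitely generated group, so it is zero.

A real bundle of rank $r$ over a complex of dimension less than $2(r-1)$ has a nowhere zero section if its stable cohomotopy Euler class vanishes \cite[Part II, \S4]{CJ}. This applies here because $N'\ge\max(a',b')+2$.
\end{proof}

\begin{proof} (of Theorem \ref{general}(i)).
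Let $E$ be a Lubin-Tate theory of height $2$ at the prime $2$, and let $x,y\in E^0BV$ be the Euler classes of $L_1,L_2$. Over $V$ we have $L_3=L_1\otimes L_2^{-1}$, whose Euler class is a unit times $x-y$. Since $E^*BV$ is even, two Gysin sequences show that the kernel of $E^0BV\to E^0(P^{2a+1}\times P^{2b+1})$ is $(x^{a+1},y^{b+1})$. A biskew map forces $(x-y)^N$ into this ideal.

Map to Drinfeld's ring $\mathcal O$ of full level $2$ structures. It is regular local with parameters $x,y$ \cite[\S4]{Dri}. Over $\mathcal O$ the $2$-series is a unit times the polynomial whose roots are $0$, $x$, $y$ and the formal difference of $x$ and $y$. Comparing linear terms gives $2=\omega xy(x-y)$, with $\omega$ a unit.

Suppose the triple is not unobstructed, and let $k$ be least such that $c\le k$ at some point of $\Delta_k$. By Pascal's rule there is such a point with $p+q=N+k$. For $j\le k$, let $f_j\in\mathbb Q[x,y]$ be obtained from $2^{-j}(x-y)^{N+j}$ by deleting the monomials in $(x^{a-j+1},y^{b-j+1})$. For $j<k$ the polynomial $f_j/2$ is integral, and $f_{j+1}$ is the truncation of $(x-y)f_j/2$. So $f_k$ is integral, and it has an odd coefficient. In $\mathcal O$ we have
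\[ f_j\equiv\omega xyf_{j+1}\mod(x^{a-j+1},y^{b-j+1})\qquad(j<k). \]
Hence $(x-y)^N\equiv\omega^k(xy)^kf_k$ modulo $(x^{a+1},y^{b+1})$.

The associated graded ring of $\mathcal O$ is polynomial on $x,y$ over a field of characteristic $2$. In it $x^{a+1},y^{b+1}$ form a regular sequence, so they generate the initial ideal of $(x^{a+1},y^{b+1})$. The leading form of $(xy)^kf_k$ is not in that ideal. This is a contradiction.
\end{proof}

\section{Examples}

We now specialize Theorem \ref{general} to the three problems of the introduction.

\subsection{Axial maps}
For the lower bound in Theorem \ref{axial}, take $a=\fl{(m-1)/2}$, $b=\fl{(n-1)/2}$ and $2N=K(2a,2b)=K(m-1,n-1)$. This triple is not unobstructed, so $\ax(m,n)\ge2N$.

For the upper bound, take $a=\fl{m/2}+C_2$, $b=\fl{n/2}+C_2$ and $2N=K(2a,2b)+2$. This triple is unobstructed, so
\[ \ax(m,n)\le K(m+2C_2,n+2C_2)+2C_2+1. \]
We may take $C=2C_2+1$.

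Both $\ax(m,n)$ and $K(m,n)$ lie between the two bounds. Along each diagonal of the square $[1,X]^2$, the sum of $K(m+C,n+C)-K(m-1,n-1)$ telescopes. It is $O(X)$, since $0\le K(m,n)\le m+n$. There are fewer than $2X$ diagonals, so the mean is bounded. This proves Theorem \ref{axial}.

\subsection{Immersions}
On the diagonal, the function $K$ reduces to Davis's function.

\begin{lemma}
$K(n,n)\le D(n+2)+4$.
\end{lemma}

\begin{proof}
It suffices to find, for $p\ge q$, an integer $m$ with $(p+q)/2\le m\le p$ and $\alpha(m)\le c(p,q)+2$. Put $p_i=\fl{p/2^i}$ and $q_i=\fl{q/2^i}$, and let $i$ be least with $p_i\le q_i+1$. We have $c(t,t)=\alpha(t)$ and $c(t,t-1)=\alpha(t)-1$. Hence
\[ c(p,q)\ge c_i(p,q)\ge c(p_i,q_i)\ge\alpha(p_i)-1. \]
If $i=0$, take $m=p$. Otherwise take $m=2^{i-1}p_{i-1}$. Then $\alpha(m)\le\alpha(p_i)+1$, and $p+q<2^{i-1}(p_{i-1}+q_{i-1}+2)\le2m$.
\end{proof}

By Adem, Gitler and James \cite{AGJ}, for $d>n$ there is an axial map $P^n\times P^n\to P^d$ if and only if $P^n$ immerses in $\R^d$. Since $\ax(n,n)\ge n$, Theorem \ref{axial} gives
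\[ \imm(n)\le\ax(n,n)+1\le D(n+C+2)+C+5. \]
After enlarging $C$, this is the upper bound in Theorem \ref{immersion}. The lower bound is Davis's theorem. The sum of $D(n+C)-D(n)$ over $n\le X$ telescopes to $O(X)$, which gives the statement about the mean.

\subsection{Sections of multiples of the Hopf bundle}
An orthonormal set of $r$ sections of $k\xi_m$ is a section of a bundle whose fiber is the Stiefel manifold $V_r(\R^k)$. A biskew map $S^m\times S^{r-1}\to S^{k-1}$ is a section of the larger bundle whose fiber is the space of odd maps $S^{r-1}\to S^{k-1}$. By Haefliger and Hirsch \cite{HH}, the inclusion of fibers is $(2(k-r)-1)$-connected. So the existence of $r$ sections implies $\ax(m,r-1)<k$, and the converse holds if $m<2(k-r)$. Theorem \ref{fields} now follows from Theorem \ref{axial}.

\end{document}
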